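\documentclass[12pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.8in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ep}{\varepsilon}

\title{The Erd\H{o}s--Simonovits Supersaturation Conjecture\\ Fails for Sidorenko Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Erd\H{o}s and Simonovits conjectured that a graph with substantially more than $\ex(n,H)$ edges has, up to a constant factor, at least as many copies of the bipartite graph $H$ as a random graph of the same density. We show that this is false even when $H$ satisfies Sidorenko's conjecture. For every $m$ we construct such an $H$ with $\ex(n,H)=O(n^{5/3-\ep})$, together with graphs having $\Theta(n^{5/3})$ edges whose number of copies of $H$ falls short of the prediction by a factor of $n^m$. The bound on $\ex(n,H)$ uses random sampling, as in Spiro's work on hypergraph-weighted independent sets.
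\end{abstract}

\section{Introduction}
The Tur\'an number $\ex(n,H)$ is the largest number of edges in an $n$-vertex graph with no copy of $H$. Beyond this point one copy is forced, and the supersaturation problem is to say how many more must follow.

For bipartite $H$, the general lower bounds come from random sampling. This approach was used by Ferber, McKinley, and Samotij~\cite{FMS} to count $H$-free graphs, and was developed further by Jiang and Longbrake~\cite{JL} and by Spiro~\cite{Spiro}. The bounds it gives are typically far below the number of copies in a random graph, and it has long been conjectured that the random count is the truth. In this paper we turn the sampling method against that conjecture. We first state the counterexample, and then the result on projective planes that lies behind it.

\subsection{The Erd\H{o}s--Simonovits Conjecture}
Let $\#(H,G)$ be the number of copies of $H$ in $G$. For an $n$-vertex graph $G$, put $p=p(G)=e(G)/n^2$.

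\begin{conj}[Erd\H{o}s and Simonovits~\cite{ES84,Sim}]\label{conj}
For every bipartite graph $H$ containing a cycle there are $C,c>0$ such that every $n$-vertex graph $G$ with $e(G)\ge C\,\ex(n,H)$ has $\#(H,G)\ge c\, n^{v(H)}p^{e(H)}$.
\end{conj}

The conjecture is also stated with any $C>1$, or with $\ex(n,H)$ replaced by an upper bound of the form $n^{2-\alpha}$. The random count is known to hold above the classical upper bounds for complete bipartite graphs, even cycles, and the cube; see \cite{ES84,FS,MS}, and \cite{JS} for hypercubes.

A graph $H$ is \emph{Sidorenko} if every $G$ admits at least $n^{v(H)}(2p)^{e(H)}$ homomorphisms from $H$ \cite{Sid}. It is well known that Conjecture~\ref{conj} for $H$ implies that $H$ is Sidorenko. Conversely, a Sidorenko graph has the random count whenever $p\ge n^{-\delta}$ for a small enough $\delta=\delta(H)$. We recall that a counterexample to Sidorenko's conjecture was announced by OpenAI in 2026, though we have not checked it and do not use it. Any such graph also violates Conjecture~\ref{conj}. This leaves the question of whether Conjecture~\ref{conj} holds for the graphs that do satisfy Sidorenko's inequality, and as far as we know no other obstruction has been found. We show that it does not.

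\begin{thm}\label{main}
There is an $\ep>0$ such that for every positive integer $m$ there is a connected bipartite graph $H$ with the following properties.
\begin{itemize}
\item[(i)] $H$ is Sidorenko.
\item[(ii)] $\ex(n,H)=O(n^{5/3-\ep})$.
\item[(iii)] For all large $n$ there is an $n$-vertex graph $G$ with $e(G)=\Theta(n^{5/3})$ and
\[\#(H,G)=O\left(n^{-m}\cdot n^{v(H)}p^{e(H)}\right).\]
\end{itemize}
\end{thm}

Both the surplus of edges and the shortage of copies are polynomial, so all of the above versions of Conjecture~\ref{conj} fail for $H$.

\subsection{Projective Planes}
Let $I_q$ be the point-line incidence graph of $\PG(2,q)$. It has $\Theta(q^2)$ vertices and density $\Theta(1/q)$, so the random count for a graph $F$ has order $q^{2v(F)-e(F)}$. Borb\'enyi, Fekete, Hru\v{s}kov\'a, and Lamaison~\cite{BFHL} compared homomorphism counts in $I_q$ with those in random graphs, and noted that injective counts can differ, as they do for $C_4$ and for the configurations of Pappus and Desargues. We need a graph which is scarce in $I_q$ and yet cannot be avoided by far sparser graphs.

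\begin{thm}\label{plane}
There are a connected bipartite graph $F$ and a constant $c>0$ such that
\begin{itemize}
\item[(a)] $\ex(n,F)=O(n^{3/2-c})$, and
\item[(b)] $\#(F,I_q)=O(q^{2v(F)-e(F)-1})$ for prime powers $q\equiv 2\pmod 3$.
\end{itemize}
\end{thm}

In the spirit of von Staudt's constructions, $F$ encodes the equation $\sigma^2-\sigma\rho+\rho^2=0$. The random count charges this as one condition, but over $\F_q$ it forces both $\sigma=0$ and $\rho=0$. Anisotropic forms have been used to avoid subgraphs since the work of Brown~\cite{Brown}. The main difficulty here is to show that the copies with $\sigma=\rho=0$ have a counterpart in \emph{every} graph with $n^{3/2-o(1)}$ edges.

\subsection{Sampling and Shrinking}
Spiro~\cite{Spiro} measures a vertex set by the number of edges it induces in one hypergraph, while requiring it to be independent in another. To prove supersaturation, he samples some parts at random and shrinks others to a single vertex, keeping enough weight for an extremal bound to apply to what is left.

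Part of our argument resembles this, with weight measured by certain $8$-vertex subgraphs called flags. Random sampling removes the small sets which block a flag from extending to a Desargues configuration. Shrinking two parts to single vertices then leaves a problem about even cycles, which we solve by Janzer's method~\cite{J1,J2}. A second use of sampling applies $\ex(\cdot,F)$ at a smaller scale in order to control codegrees. We use the sampling idea of \cite{Spiro} but none of its theorems.

\textbf{Organization.} Section~\ref{sec:main} derives Theorem~\ref{main} from Theorem~\ref{plane}. Section~\ref{sec:count} defines $F$ and proves Theorem~\ref{plane}(b). Most of the work is in Section~\ref{sec:turan}, which proves Theorem~\ref{plane}(a). Section~\ref{sec:end} lists some questions.

\section{Proof of Theorem~\ref{main}}\label{sec:main}
We use the regularization lemma of Erd\H{o}s and Simonovits~\cite{ES70} in the form given in \cite[Section 2.1]{J2}, followed by passing to a bipartite subgraph with half of the edges.

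\begin{lem}\label{reg}
For $0<a<1$ there is a $K$ such that, for large $N$, every graph with $N$ vertices and at least $N^{1+a}$ edges has a bipartite subgraph with $n\ge N^{a(1-a)/(1+a)}$ vertices, at least $n^{1+a}/6$ edges, and maximum degree at most $Kn^a$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $F$ and $c<1/2$ from Theorem~\ref{plane}, and call the two sides of $F$ points and lines. Form $H$ from $3m$ disjoint copies of $F$ by adding a new point adjacent to all lines and a new line adjacent to all points, with the two new vertices adjacent. Conlon, Fox, and Sudakov~\cite{CFS} proved that a bipartite graph is Sidorenko if one of its vertices is adjacent to the whole opposite side. This gives (i).

For (ii) we use the reduction argument of \cite{ES70}. Fix $a$ with $(3/2+c)^{-1}<a<2/3$, and suppose that $\ex(N,H)\ge N^{1+a}$ for infinitely many $N$. Lemma~\ref{reg} gives arbitrarily large $H$-free bipartite graphs with $n$ vertices, maximum degree at most $d=Kn^a$, and $\Omega(nd)$ edges. Since $a>1/2$, convexity gives $\Omega(d^4)$ four-cycles, so some edge $xy$ lies in $\Omega(d^3/n)$ of them.

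The graph between $N(x)\setminus\{y\}$ and $N(y)\setminus\{x\}$ therefore has at most $2d$ vertices and $\Omega(d^3/n)=\omega(d^{3/2-c})$ edges. Deleting a vertex costs at most $d$ edges, so by Theorem~\ref{plane}(a) this graph contains $6m$ disjoint copies of $F$. Some $3m$ of them have their points on the same side, and with $x$ and $y$ these form $H$. This contradiction proves (ii) with $\ep=2/3-a$.

For (iii), let $q$ be an odd power of $2$, so that $q\equiv2\pmod 3$. Let $\mathrm N$ and $\Tr$ be the norm and trace from $\F_{q^2}$ to $\F_q$. We use the bipartite norm graph $G_q$ of Alon, R\'onyai, and Szab\'o~\cite{ARS}. Its sides are two copies of $\F_{q^2}\times\F_q^*$, and $(x,\xi)$ is adjacent to $(y,\zeta)$ when $\mathrm N(x+y)=\xi\zeta$. It has $\Theta(q^3)$ vertices and $\Theta(q^5)$ edges.

\begin{claim}
For each edge of $G_q$, the graph between the remaining neighbors of its two ends is isomorphic to a subgraph of $I_q$.
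\end{claim}
\begin{proof}
By translating and scaling, we may assume that the edge joins $(0,1)$ on the first side to $(1,1)$ on the second. The remaining neighbors are $(x,\mathrm N(x+1))$ for $x\ne0,-1$ and $(y,\mathrm N(y))$ for $y\ne0,1$. Put $X=(x+1)/x$ and $Y=y/(y-1)$, which are nonzero and determine $x$ and $y$. We have
\[\frac{x+y}{(x+1)y}=1-\frac1{XY}.\]
The two vertices are thus adjacent exactly when $\mathrm N(XY-1)=\mathrm N(XY)$, that is, when $\Tr(XY)=1$. For distinct nonzero $Y$, the sets $\{X:\Tr(XY)=1\}$ are distinct lines of the affine plane $\F_{q^2}\cong\F_q^2$.
\end{proof}

Let $f=2v(F)-e(F)$. Since $v(H)=3mv(F)+2$ and $e(H)=3m(e(F)+v(F))+1$, we have $3v(H)-e(H)=3mf+5$. Choosing first the edge between the two new vertices, the claim and Theorem~\ref{plane}(b) give
\[\#(H,G_q)=O\left(q^5\cdot q^{3m(f-1)}\right)=O\left(q^{-3m}\cdot q^{3v(H)-e(H)}\right).\]
Given $n$, take the largest such $q$ with $v(G_q)\le n$ and add isolated vertices. Then $n=\Theta(q^3)$ and $p=\Theta(1/q)$, which gives (iii).
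\end{proof}

\section{Proof of Theorem~\ref{plane}(b)}\label{sec:count}
From now on $k=10^4$. We begin with a gadget that forces three lines to be concurrent without containing their common point.

\begin{defn}
Let $D$ be the bipartite graph with points $O,a_i,b_i,x_i$ and lines $\ell,r_i,A_i,B_i$ for $i\in\mathbb Z_k$, in which
\[r_i\sim O,a_i,b_i,\qquad a_i\sim A_i,A_{i+1},\qquad b_i\sim B_i,B_{i+1},\qquad x_i\sim A_i,B_i,\ell.\]
Let $D^-=D-x_0$, with roots $(A_0,B_0,\ell)$. The \emph{concurrency gadget} on a triple of lines $(A,\ell,\ell')$ consists of a new line $B$ and two otherwise disjoint copies of $D^-$, rooted at $(A,B,\ell)$ and $(A,B,\ell')$.
\end{defn}

The graph $D$ describes two $k$-gons which are in perspective from both a point and a line. The concurrency gadget has $12k-3$ non-root vertices and $20k-6$ edges.

\begin{lem}\label{gadget}
Three distinct lines of $\PG(2,q)$ are the roots of $O(q^{4k+1})$ concurrency gadgets in $I_q$, and of none unless they are concurrent.
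\end{lem}
\begin{proof}
Consider a copy of $D^-$. For $i\neq0$, the lines $A_i$ and $B_i$ meet $\ell$ only in $x_i$, so none of the points $a_i,b_i$ is on $\ell$. As the plane is Desarguesian, there is a collineation $\phi$ fixing every line through $O$ and every point of $\ell$, with $\phi(a_0)=b_0$. For $1\le i<k$, if $\phi(a_{i-1})=b_{i-1}$, then $\phi$ sends $A_i=a_{i-1}x_i$ to $B_i$, and hence sends $a_i=A_i\cap r_i$ to $b_i$. It follows that $\phi$ sends $A_0=a_{k-1}a_0$ to $B_0$. Since $\phi$ fixes $A_0\cap\ell$, the roots are concurrent.

Given its roots, a copy of $D^-$ is determined by $O$, by $x_1,\dots,x_{k-1}\in\ell$, and by the successive choices $a_i\in A_i$ for $0\le i\le k-2$. So there are $O(q^{2k})$ copies. In a concurrency gadget, both $\ell$ and $\ell'$ pass through $A\cap B$. This gives concurrency and leaves $O(q)$ choices for $B$.
\end{proof}

Let $\Theta$ consist of a cycle $w_0w_1\cdots w_{2k-1}$ and three disjoint paths of length $2k-1$ with new interior vertices. For $j=1,2,3$, the $j$th path joins $w_{2j}$ to $w_{2j+1}$ and is called \emph{detour $j$}. A vertex of the bipartite graph $\Theta$ is \emph{even} if it is on the side of $w_0$, and \emph{odd} otherwise.

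We single out five cycles $C_0,\dots,C_4$ of $\Theta$, each obtained from the base cycle by replacing some edges with their detours. Within each of these cycles, every vertex receives a type. Odd vertices have type $h$, and even vertices have type $0$ except as shown below. The last two columns refer to those even vertices of a detour, including its first vertex, which lie on the cycle.
\[
\begin{array}{c|c|c|c|c}
 &\text{detours used}& w_0 & w_2\text{ and detour }1 & w_4\text{ and detour }2\\\hline
C_0&\text{none}&0&0&0\\
C_1&1&1&0&0\\
C_2&1,2&2&0&0\\
C_3&3&0&1&2\\
C_4&1,2,3&2&1&2
\end{array}
\]

\begin{defn}
The \emph{main lines} are:
\begin{itemize}
\item a line $\ell$ and five lines $R_0,R_1,R_2,R_h,R_v$;
\item a line $Z_e$ of type $v$ for each edge $e$ of $\Theta$;
\item a line $W_{i,w}$ for each $0\le i\le4$ and $w\in C_i$, having the type of $w$ in $C_i$.
\end{itemize}
The \emph{main triples} are $(\ell,R_t,X)$ for each line $X$ of each type $t$, and the \emph{corners} $(W_{i,w},W_{i,w'},Z_{ww'})$ for each edge $ww'$ of $C_i$ with $w$ even. The graph $F$ consists of the main lines, a separate concurrency gadget on each main triple, a point $u_h$ adjacent to $\ell$ and $R_h$, and a point $u_v$ adjacent to $\ell$ and $R_v$.
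\end{defn}

The graph $F$ is connected and bipartite. Let $\lambda$ and $\tau$ be the numbers of main lines and main triples. With $N=\sum_i|C_i|$ we have $\lambda=6+e(\Theta)+N$ and $\tau=e(\Theta)+2N$, so
\begin{equation}\label{dims}
2\lambda-\tau=12+e(\Theta),\qquad 2v(F)-e(F)=2\lambda+4k\tau.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{plane}(b)]
By duality it suffices to count the copies which send lines to lines. In such a copy every main triple is concurrent, so each line of type $t$ passes through $O_t=\ell\cap R_t$. Moreover $O_h=u_h\ne u_v=O_v$. Choose affine coordinates with $\ell$ at infinity, $O_h$ horizontal, and $O_v$ vertical. Each corner then consists of three distinct lines through an affine point, one horizontal and one vertical. Hence the lines of type $t\in\{0,1,2\}$ have a finite nonzero slope $m_t$.

Let $Z_e$ be the line $x=z_e$, and orient each $C_i$ in the direction $w_0\to w_1$. The \emph{width} of a vertex of $C_i$ is $z_{e'}-z_e$, where $e$ enters it and $e'$ leaves it. The corners of $C_i$ form a closed polygon, so the sum of slope times width over its even vertices is zero.

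Let $a,p_1,p_2$ be the widths of $w_0,w_2,w_4$ in $C_0$, and note that $a\neq0$ because the lines $Z_e$ are distinct. Let $S$ be the total width of the even vertices of $C_0$, and let $s_j$ be the change in this total caused by using detour $j$. With $\sigma=m_1-m_0$ and $\rho=m_2-m_0$, the five cycles give
\begin{align*}
m_0S&=0,\\
m_0(S+s_1)+\sigma a&=0,\\
m_0(S+s_1+s_2)+\rho a&=0,\\
m_0(S+s_3)+\sigma p_1+\rho p_2&=0,\\
m_0(S+s_1+s_2+s_3)+\rho a+\sigma(p_1+s_1)+\rho(p_2+s_2)&=0.
\end{align*}
The first and last equations minus the third and fourth give $\sigma s_1+\rho s_2=0$. The first three give $m_0s_1=-\sigma a$ and $m_0s_2=(\sigma-\rho)a$. Therefore
\[\sigma^2-\sigma\rho+\rho^2=0.\]
The polynomial $x^2+x+1$ has no root in $\F_q$, so $\sigma=\rho=0$. It follows that $S=s_1=s_2=s_3=0$. These are four independent linear conditions on the $z_e$, because $S$ is a nonzero form and only $s_j$ involves the edges of detour $j$.

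There are $O(q^2)$ choices for $\ell$, then $O(q^3)$ for $O_h$, $O_v$ and $O_0=O_1=O_2$, then $O(q^5)$ for the lines $R_t$, and $O(q^{e(\Theta)-4})$ for the lines $Z_e$. One line of each polygon determines the rest of it, which gives a further $O(q^5)$ choices. By \eqref{dims}, the main lines can thus be placed in $O(q^{2\lambda-\tau-1})$ ways, and they determine $u_h$ and $u_v$. By Lemma~\ref{gadget} and \eqref{dims}, the number of copies is
\[O\left(q^{2\lambda-\tau-1+(4k+1)\tau}\right)=O\left(q^{2v(F)-e(F)-1}\right).\qedhere\]
\end{proof}

\section{Proof of Theorem~\ref{plane}(a)}\label{sec:turan}
We first describe the plan. In a dense enough graph whose codegrees are not too large, almost any three lines through a point support many concurrency gadgets. If many pairs of lines also have a second common point, then $F$ can be embedded with all of its main lines through one point. Otherwise the graph resembles part of a projective plane, and we find the five polygons inside a partial Latin square. Large codegrees are ruled out by running the same argument inside a neighborhood.

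All statements in this section concern sequences of graphs with $n\to\infty$. We write $X\ll Y$ if $X=O(n^{-\delta}Y)$ for some fixed $\delta>0$, and $X\gtrsim Y$ if $X\ge n^{-o(1)}Y$. If $X\ll Y$ fails, then $X\gtrsim Y$ along a subsequence, and we pass to it without comment. Put $s=v(F)$ and $\gamma=10^{-3}$.

\begin{defn}
Let $G$ be bipartite with sides $P$ (points) and $L$ (lines). A triple of distinct lines $(A,B,\ell)$ is \emph{linked} if, for every set $Z$ of at most $s$ other vertices, $G-Z$ has a copy of $D^-$ rooted at $(A,B,\ell)$. A triple of distinct lines $(A,\ell,\ell')$ is \emph{good} if there are more than $s$ lines $B$ for which $(A,B,\ell)$ and $(A,B,\ell')$ are both linked.

A \emph{star} is a point together with an ordered triple of distinct neighbors, and it is \emph{bad} if the triple is not good. A \emph{$2$-path} is an ordered path with two edges, and it is \emph{simple} if its ends have exactly one common neighbor.
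\end{defn}

Adding gadgets one at a time gives the following criterion.
\begin{itemize}
\item[$(*)$] Suppose that the main lines and $u_h,u_v$ are mapped injectively into $G$, so that the four edges at $u_h,u_v$ are present and every main triple is good. Then $G$ contains $F$.
\end{itemize}

We also need a version of Janzer's lemma on cycles without conflicts~\cite{J1,J2}. Its proof uses degree weights, as in \cite{JS,KLLT}. If the vertices and edges of a graph carry sets of labels, we call a closed walk of length $2k$ \emph{clean} when the $4k$ label sets along it are pairwise disjoint. Our vertices always have at least one label, so clean walks are cycles.

\begin{lem}\label{cycle}
Let $\Gamma$ be a graph with $N\ge1$ vertices and no isolated vertex, in which each vertex and edge has at most $5$ labels. Suppose that for each vertex $v$ and each label, at most $\theta\deg(v)$ neighbors $w$ of $v$ have that label on $w$ or on $vw$. If $\theta N^{1/k}<10^{-3}k^{-3}$, then $\Gamma$ has a clean closed walk of length $2k$.
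\end{lem}
\begin{proof}
Let $Q(v,w)=(\deg(v)\deg(w))^{-1/2}$ on edges and $Q(v,w)=0$ otherwise. Weight each walk by the product of $Q$ over its steps. The closed walks of length $2j$ have total weight $h_j=\operatorname{tr}Q^{2j}$, and $h_j\ge1$ since $1$ is an eigenvalue. H\"older's inequality gives $h_{k-1}\le N^{1/k}h_k^{1-1/k}\le N^{1/k}h_k$.

Take a closed walk $v_0v_1\cdots v_{2k}$ which is not clean. After one of $4k$ rotations and reflections, $v_1$ or $v_0v_1$ shares a label with a vertex or edge of the half $v_kv_{k+1}\cdots v_{2k}$. Given this half, at most $\beta\deg(v_0)$ neighbors $v_1$ qualify, where $\beta=15k\theta$. By Cauchy--Schwarz, the weight of the possible first halves is at most $\sqrt\beta\,R(v_0,v_k)$, where
\[R(v,y)^2=\sum_{w\sim v}\frac{Q^{k-1}(w,y)^2}{\deg(w)}.\]
Note that $\sum_{v,y}R(v,y)^2=h_{k-1}$. The walks which are not clean therefore have weight at most
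\[4k\sqrt\beta\sum_{v,y}Q^k(v,y)R(v,y)\le4k\sqrt{\beta h_kh_{k-1}}<h_k.\qedhere\]
\end{proof}

The next statement is the technical core. It allows unbalanced graphs, because we will apply it inside a neighborhood.

\begin{prop}\label{stars}
Let $n^\gamma\le d_P\le d_L\le n$, let $1\le T_P\le T_L$, let $0<\kappa\le1$, and put $E=d_Pd_L/\kappa$. Let $G$ be bipartite on at most $n$ vertices, with at most $E/d_P$ points, each of degree at most $d_P$, and at most $E/d_L$ lines, each of degree at most $d_L$. Call a $2$-path \emph{light} if its ends are points with at most $T_P$ common neighbors, or lines with at most $T_L$ common neighbors. Assume that
\begin{itemize}
\item[(i)] the numbers of non-light $2$-paths centered in $P$ and in $L$ are $\ll Ed_P$ and $\ll Ed_L$, respectively;
\item[(ii)] $\kappa^2d_P^2d_L\ge n^\gamma T_PT_L$ and $\kappa^2d_Pd_L^2\ge n^\gamma T_L^2$.
\end{itemize}
Then the number of bad stars is $\ll Ed_P^2$. If moreover $G$ is $F$-free, then the number of non-simple $2$-paths centered in $P$ is $\ll Ed_P$.
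\end{prop}
\begin{proof}
The second inequality in (ii) implies
\begin{equation}\label{slack}
T_L^2\ll\kappa d_Pd_L^2,\qquad T_L\ll\kappa d_Pd_L.
\end{equation}
A \emph{flag} is a tuple of distinct points $O,a,b,x$ and distinct lines $r,A,B,\ell$ such that $OraAx\ell$ and $OrbBx\ell$ are paths all of whose $2$-paths are light. The flag is \emph{blocked} if $(A,B,\ell)$ is not linked.

\begin{claim}\label{flags}
The number of blocked flags is $\ll d_P^4d_L^4$.
\end{claim}
\begin{proof}
Suppose that there are $\gtrsim d_P^4d_L^4$ blocked flags. For each unlinked triple $(A,B,\ell)$, fix a set $Z$ of at most $s$ other vertices which meets every copy of $D^-$ with these roots.

We first discard the flags in which $Z$ contains one of $O,r,a,b$. There are at most $Ed_P^2$ choices for $(x,A,B,\ell)$. Given these, $O(d_LT_L^2)$ flags have $O$ or $r$ in $Z$: choose the edge $Or$, and then choose $a$ and $b$ using lightness. Similarly, $O(d_Pd_LT_L)$ flags have $a$ or $b$ in $Z$. By \eqref{slack} and $d_P\le d_L$, we discard $\ll d_P^4d_L^4$ flags.

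Now keep each vertex of $G$ independently with probability $1/2$. A remaining flag \emph{survives} if its eight vertices are kept and no vertex of $Z\setminus\{x\}$ is kept. This has probability at least $2^{-8-s}$, so we may fix an outcome in which $\gtrsim d_P^4d_L^4$ flags survive.

Next we shrink the parts containing $O$ and $\ell$ to single vertices. Since $|P||L|\le d_Pd_L/\kappa^2$, some pair $(O,\ell)$ belongs to $\gtrsim\kappa^2d_P^3d_L^3$ surviving flags. View each of them as an edge between $(a,r,b)$ and $(A,x,B)$ in an auxiliary bipartite graph. Its two sides have at most $d_Pd_L^2$ and $d_P^2d_L$ vertices. After repeatedly deleting vertices of small degree, we obtain a nonempty graph $\Gamma$ in which every $(a,r,b)$ has degree $\gtrsim\kappa^2d_P^2d_L$ and every $(A,x,B)$ has degree $\gtrsim\kappa^2d_Pd_L^2$. Label each vertex of $\Gamma$ by its three entries.

Fix $(a,r,b)$. At most $T_P^2$ of its neighbors have a prescribed $x$, since $A\in N(a)\cap N(x)$ and $B\in N(b)\cap N(x)$. At most $T_LT_P$ have a prescribed $A$, since $x\in N(A)\cap N(\ell)$ and then $B\in N(b)\cap N(x)$. The same holds for $B$. So at most $3T_PT_L$ neighbors of $(a,r,b)$ carry a given label. Dually, at most $3T_L^2$ neighbors of $(A,x,B)$ carry a given label.

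By (ii), Lemma~\ref{cycle} applies with $\theta=n^{-\gamma+o(1)}$ and $N\le2n^3$, as $3/k<\gamma$. A clean cycle together with $O$ and $\ell$ is a copy of $D$ whose vertices were all kept. Deleting $x_0$ leaves a copy of $D^-$ which avoids the set $Z$ of $(A_0,B_0,\ell)$, a contradiction.
\end{proof}

Suppose now that there are at least $(2s+5)\eta Ed_P^2$ bad stars, with $\eta=n^{-o(1)}$. For distinct neighbors $A,B$ of a point $x$, call $(x,A,B)$ a \emph{frame} if $(A,B,\ell)$ is linked for all but at most $\eta d_P$ neighbors $\ell$ of $x$. Call the edge $xA$ \emph{poor} if $(x,A,B)$ is a frame for at most $s$ lines $B$. An edge $xA$ which is not poor lies in at most $2(s+1)\eta d_P^2$ bad stars $(x;A,\ell,\ell')$. Since $e(G)\le E$, at least $3\eta E$ edges are poor.

Start with the poor edges. Delete those which lie in more than $\eta d_P/100$ non-light $2$-paths centered at their point, or in more than $\eta d_L/100$ centered at their line. By (i) this removes $\ll E$ edges. Then repeatedly delete points of degree below $\eta d_P/4$ and lines of degree below $\eta d_L/4$. The resulting graph $G'$ has at least $\eta E$ edges.

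Each edge $Aa$ of $G'$ extends in $\gtrsim d_Pd_L$ ways to a path $xAar$ in $G'$ whose two $2$-paths are light. So the number $M$ of such paths is $\gtrsim Ed_Pd_L$. By Cauchy--Schwarz, the number of pairs $xAar$, $xBbr$ of such paths with the same ends is at least
\[\frac{M^2}{|P||L|}\gtrsim M\kappa d_Pd_L.\]
At most $MT_P$ pairs have $b=a$. Since $xA$ is poor, at most $M(s+1)T_L$ pairs have $B=A$ or have $(x,A,B)$ a frame. By \eqref{slack}, $\gtrsim d_P^3d_L^3$ other pairs remain.

Each remaining pair extends to $\gtrsim d_Pd_L$ blocked flags. Indeed, $r$ has at least $\eta d_L/4$ neighbors $O$, and $x$ has more than $\eta d_P$ neighbors $\ell$ with $(A,B,\ell)$ unlinked. Lightness and distinctness exclude at most $\eta d_L/50+3$ and $\eta d_P/50+3$ of these, respectively. This contradicts Claim~\ref{flags} and proves the bound on bad stars.

Finally, suppose that at least $\eta Ed_P$ non-simple $2$-paths are centered in $P$, with $\eta=n^{-o(1)}$. At least half of them have a center of degree at least $\eta d_P/2$. Hence there are $\gtrsim Ed_P^{\lambda-1}$ ways to choose a point $x$ and map the main lines injectively into $N(x)$, so that $\ell$ and $R_h$ have a second common neighbor $x'$. The number of these maps in which some main triple is not good is $\ll Ed_P^2\cdot d_P^{\lambda-3}$. Take any other map and put $u_v=x$ and $u_h=x'$. By $(*)$, $G$ contains $F$.
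\end{proof}

To verify hypothesis (i), we apply the extremal function of $F$ at a smaller scale.

\begin{lem}\label{sample}
Let $0<\alpha<\beta<1$ and suppose that $\ex(N,F)=O(N^{1+\alpha})$. If $\Delta$ is large, then in an $F$-free bipartite graph, a vertex $O$ of degree at most $\Delta$ is the first vertex of $O(\Delta^{1+\alpha(1-\beta)/(1-\alpha)})$ $2$-paths whose ends have more than $\Delta^\beta$ common neighbors.
\end{lem}
\begin{proof}
An $F$-free bipartite graph with sides of sizes $N\le N'$ has $O(N'N^\alpha)$ edges, as one sees by keeping a random set of $N$ vertices from the larger side.

Let $W$ be the set of last vertices of the $2$-paths in question. Their number $e$ equals the number of edges between $N(O)$ and $W$, and $e\ge|W|\Delta^\beta$. Pad $N(O)$ with isolated vertices to size $\lceil\Delta\rceil$. If $|W|\ge\Delta$, then $e=O(|W|\Delta^\alpha)$, which is impossible. So $|W|\Delta^\beta\le e=O(\Delta|W|^\alpha)$. This gives $|W|=O(\Delta^{(1-\beta)/(1-\alpha)})$, and the bound on $e$ follows.
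\end{proof}

\begin{prop}\label{linear}
Let $G$ be an $F$-free bipartite graph with at most $n$ vertices and maximum degree at most $d=\sqrt n$. Then the number of bad stars is $\ll nd^3$, and the number of non-simple $2$-paths is $\ll nd^2$.
\end{prop}
\begin{proof}
We apply Proposition~\ref{stars} three times.

\begin{claim}\label{weak}
$\ex(N,F)=O(N^{1.52})$.
\end{claim}
\begin{proof}
Let $\alpha_0$ be the infimum of those $\alpha>0$ with $\ex(N,F)=O(N^{1+\alpha})$. The K\H{o}v\'ari--S\'os--Tur\'an theorem gives $\alpha_0<1$. Suppose that $\alpha_0>0.51$, and let $\delta>0$ be small. Lemma~\ref{reg} gives arbitrarily large $F$-free bipartite graphs with $n$ vertices, maximum degree at most $\Delta=Kn^{\alpha_0-\delta}$, and $\Omega(n\Delta)$ edges.

Take $d_P=d_L=\Delta$, $\kappa=\Delta/n$, and $T_P=T_L=\Delta^{\alpha_0+2\delta}$. Lemma~\ref{sample} with $\alpha=\alpha_0+\delta$ gives (i). Condition (ii) reads $\Delta^{5-2\alpha_0-4\delta}\ge n^{2+\gamma}$, which holds because $\alpha(5-2\alpha)>2.02$ on $[0.51,1]$. So the number of non-simple $2$-paths centered in $P$ is $\ll n\Delta^2$. The number of simple ones is at most $n^2\ll n\Delta^2$. But by convexity there are $\Omega(n\Delta^2)$ in total, a contradiction.
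\end{proof}

\begin{claim}\label{heavy}
The number of $2$-paths in $G$ whose ends have more than $d^{0.49}$ common neighbors is $\ll nd^2$.
\end{claim}
\begin{proof}
Suppose not. By the pigeonhole principle there are a vertex $O$ and a number $d^{0.49}<t\le d$ such that the set
\[W=\{w\ne O:\ t/2<|N(w)\cap N(O)|\le t\}\]
sends $\gtrsim d^2$ edges to $N(O)$. Let $J$ be the graph formed by these edges, with points $W$ and lines $N(O)$. Since $e(J)\le d^2$, we have $|W|\le2d^2/t$. For $J$ we may therefore take
\[d_P=t,\quad d_L=d,\quad \kappa=\frac t{2d},\quad E=2d^2,\quad T_P=t^{0.6},\quad T_L=d^{0.6}.\]

By Claim~\ref{weak}, Lemma~\ref{sample} applies with $\alpha=0.52$ and $\beta=0.6$, and its exponent is below $1.44$. So $J$ has $O(d^{2.44})\ll Et$ non-light $2$-paths centered at points, and $O(Et^{0.44})\ll Ed$ centered at lines. This is (i). Condition (ii) asks that $t^{3.4}\ge4n^\gamma d^{1.6}$ and $t^3\ge4n^\gamma d^{1.2}$. Both hold, since $t>d^{0.49}$ and $n^\gamma=d^{0.002}$.

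Hence the number of non-simple $2$-paths of $J$ centered in $W$ is $\ll d^2t$. At most $d^2$ simple ones are centered in $W$. But the total is at least $e(J)(t/2-1)\gtrsim d^2t$, a contradiction.
\end{proof}

Now apply Proposition~\ref{stars} to $G$ with $d_P=d_L=d$, $\kappa=1/d$, and $T_P=T_L=d^{0.49}$. Claim~\ref{heavy} gives (i), and (ii) reads $d\ge n^\gamma d^{0.98}$. Exchanging the two sides deals with the $2$-paths centered at lines.
\end{proof}

It remains to find the five polygons.

\begin{proof}[Proof of Theorem~\ref{plane}(a)]
Suppose that no $c>0$ works. Applying Lemma~\ref{reg} with $a<1/2$ tending slowly to $1/2$, we obtain $F$-free bipartite graphs $G$ with $n\to\infty$ vertices, maximum degree at most $d=\sqrt n$, and $\eta nd$ edges, where $\eta=n^{-o(1)}$.

Call a $2$-path centered at a line \emph{usable} if it is simple. Call a $2$-path $\ell OA$ centered at a point $O$ \emph{usable} if it is simple and $(\ell,R,A)$ is good for all but at most $\eta d/(100s)$ neighbors $R$ of $O$. By Proposition~\ref{linear}, the number of unusable $2$-paths is $\ll nd^2$.

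\begin{claim}\label{latin}
There are a line $\ell$, distinct points $O_1,O_2,O_3$ of degree at least $\eta d/4$, disjoint sets $X_i\subseteq N(O_i)$, and a set $\mathcal T\subseteq X_1\times X_2\times X_3$ of $\gtrsim d^2$ good triples with the following properties. For each $A\in X_i$, the path $\ell O_iA$ is usable. Any two entries of a triple of $\mathcal T$ determine the third.
\end{claim}
\begin{proof}
Delete the edges lying in more than $\eta d/100$ unusable $2$-paths, and then repeatedly delete vertices of degree below $\eta d/4$. At least $\eta nd/2$ edges remain. The remaining graph thus has $\gtrsim nd^3$ paths $\ell OAx$, starting at a line, whose two $2$-paths are usable. By simplicity, two such paths with the same ends are internally disjoint. By convexity, there are $\gtrsim n^2d^3$ ordered triples of distinct paths $\ell O_iA_ix$ with common ends.

Discard a triple of paths if the star $(x;A_1,A_2,A_3)$ is bad or contains a non-simple $2$-path. The number of such stars is $\ll nd^3$. A star and $\ell$ together determine the $O_i$, so the number discarded is $\ll n^2d^3$. Some choice of $(\ell,O_1,O_2,O_3)$, out of at most $nd^3$, therefore occurs in $\gtrsim d^2$ of the remaining triples of paths. Let $\mathcal T$ consist of the corresponding triples $(A_1,A_2,A_3)$, and let $X_i$ be the set of their $i$th entries.

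The sets $X_i$ are disjoint because $O_i$ is the only common neighbor of $\ell$ and $A_i$. Any two of the $A_i$ determine $x$. Then $x$ determines the third, as the only common neighbor of $x$ and the corresponding $O_i$.
\end{proof}

Define a bipartite graph $\Gamma$ whose vertices are the $5$-tuples of distinct elements of $X_1$ and the $5$-tuples of distinct elements of $X_2$. Join $(A_0,\dots,A_4)$ to $(B_0,\dots,B_4)$ by an edge of color $z\in X_3$ if $(A_i,B_i,z)\in\mathcal T$ for all $i$. Label vertices by their entries and edges by their colors.

The graph $\Gamma$ has at most $2d^5$ vertices, and by convexity it has $\gtrsim d^6$ edges. Each vertex is in at most one edge of a given color, and has at most five neighbors containing a given entry. Passing to a subgraph of minimum degree $\gtrsim d$ and applying Lemma~\ref{cycle} shows that
\begin{equation}\label{dense}
\text{every set of $\gtrsim d^6$ edges of $\Gamma$ contains a clean cycle of length $2k$.}
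\end{equation}

Call an edge $e$ of $\Gamma$ \emph{fragile} if some set $Z$ of at most $s$ labels, none of them on $e$ or its ends, meets every clean $2k$-cycle through $e$. We claim that the number of fragile edges is $\ll d^6$. Keep each label independently with probability $1/2$. Retain a fragile edge if the eleven labels on it and its ends are kept and no label in its set $Z$ is kept. In expectation, at least a $2^{-11-s}$ fraction of the fragile edges is retained. No clean $2k$-cycle consists of retained edges, so the claim follows from \eqref{dense}.

By \eqref{dense} again, there is a clean cycle $w_0\cdots w_{2k-1}$ with no fragile edge, and we may take $w_0$ to have its entries in $X_1$. For $j=1,2,3$ in turn, choose a clean $2k$-cycle through $w_{2j}w_{2j+1}$ which avoids all labels used so far, other than those on this edge and its ends. Fewer than $s$ labels are ever used, so this is possible. We obtain a copy of $\Theta$ in $\Gamma$ whose label sets are pairwise disjoint.

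Map $Z_e$ to the color of $e$, map $W_{i,w}$ to the $i$th entry of $w$, and map $\ell$ to the line $\ell$ of Claim~\ref{latin}. These lines are distinct. Every corner is mapped into $\mathcal T$, so it is good. The lines of types $0,1,2$ lie in $X_1$, those of type $h$ lie in $X_2$, and those of type $v$ lie in $X_3$.

Finally, choose distinct unused lines $R_0,R_1,R_2\in N(O_1)$, $R_h\in N(O_2)$, and $R_v\in N(O_3)$ which make the other main triples good. By usability, each choice has to avoid at most $\eta d/100+s$ of at least $\eta d/4$ candidates. Put $u_h=O_2$ and $u_v=O_3$. By $(*)$, $G$ contains $F$, a contradiction.
\end{proof}

\section{Concluding Remarks}\label{sec:end}
We have seen that Sidorenko's inequality for $H$ does not force the random number of copies of $H$, even polynomially far above $\ex(n,H)$. In the norm graphs, the inequality is met only because of homomorphisms that are not injective.

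\textbf{Quantitative Bounds.} We made no attempt to optimize $F$, and our argument gives a very small $\ep$. It would be interesting to know how long the shortage of copies can persist.

\begin{quest}
What is the supremum of those $\ep$ for which there are a Sidorenko graph $H$ and graphs $G$ with $e(G)\ge n^\ep\,\ex(n,H)$ and $\#(H,G)=o(n^{v(H)}p^{e(H)})$?
\end{quest}

\textbf{Symmetric Graphs.} Our graph $H$ is Sidorenko because of its two added vertices, which do not interfere with the equation encoded by $F$. This leaves room for Conjecture~\ref{conj} to hold for graphs which are Sidorenko by virtue of symmetry, such as those studied in \cite{JS}.

\begin{quest}
Does Conjecture~\ref{conj} hold for every weakly norming graph that contains a cycle?
\end{quest}

\end{document}
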